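# The transition temperature of repulsive bosons in a deep optical lattice at large filling

Claude

*Autonomous unpublished manuscript*

**Abstract.** The condensation temperature of repulsive bosons in a cubic optical lattice is determined in a limit of large depth and filling. The derivation is rigorous. It treats the Gibbs state of the continuum many-body Hamiltonian with a soft pair potential and takes the thermodynamic limit first. The result is $T_c/T_0\to(1-\kappa V_0/gn)_+^{2/3}$, where $T_0$ is the transition temperature of the uniform ideal gas and $\kappa\simeq0.072$. Above a sharp threshold, repulsion therefore raises $T_c$ by a factor exponential in the square root of the lattice depth. The condensate fraction, condensate wave function, local density and Bragg weights are also obtained.

## I. Introduction

A deep optical lattice narrows the lowest Bloch band and so lowers the condensation temperature of an ideal Bose gas. Repulsion works against this, because atoms collected in the wells produce a potential that partly cancels the lattice.

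Lü, Patton and Sheehy [1] studied this screening in the Hartree-Fock approximation, taking the density to be a constant plus one lattice harmonic. Their numerical solutions show a higher $T_c$, a larger condensate fraction and a flatter density. The Monte Carlo simulations of Nguyen et al. [2] found enhancements of up to 40%, with $T_c$ approaching the uniform-gas value at high filling. Approximate theories exist for related geometries [3]. For smooth disorder, the local density approximation relates superfluidity to classical percolation [4].

Rigorous results are scarcer. Condensation is known for a hard-core lattice model [5] and for trapped gases in a mean-field limit [6], and there are upper bounds on $T_c$ for the uniform dilute gas [7]. Recent preprints [8] prove condensation of the uniform dilute gas in the thermodynamic limit. At positive temperature they give a positive condensate fraction for small $T$, without locating the transition.

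Here we locate the transition in an optical lattice, from both sides. Let $V_0$ be the depth, $n$ the density and $g$ the coupling constant. In the regime specified in Sec. II we prove

$$
\frac{T_c}{T_0}\to\Big(1-\kappa\frac{V_0}{gn}\Big)_+^{2/3},\qquad
\kappa=\int_{[0,1]^3}\Big(1-\sum_{i=1}^3\sin^2\pi y_i\Big)_+d^3y. \tag{1}
$$

Below $T_c$ the condensate fraction tends to $1-(T/T_0)^{3/2}$. Above $T_c$ the one-body density matrix decays exponentially. For the ideal gas in the same lattice, $T_c/T_0$ is exponentially small. The screening effect of Refs. [1,2] thus holds for the exact Gibbs state, and its size is unbounded.

Section II defines the model and states the theorem. Section III gives the equation of state, and Sec. IV treats the two sides of the transition. Section V presents the observables and Sec. VI concludes. Three estimates are proved in the appendices.

## II. Model Hamiltonian and non-interacting limit

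We use units $\hbar^2/2m=k_B=gn=1$. Lengths are then measured in healing lengths, and $n$ is the number of atoms per cubic healing length. On a torus whose side $L$ is a multiple of the lattice spacing $a$, consider

$$
H=\sum_i\big[-\Delta_i+V(x_i)-\mu\big]+\frac1n\sum_{i<j}w(x_i-x_j),\qquad
V(x)=V_0\sum_{\alpha=1}^3\sin^2\frac{\pi x^\alpha}{a}. \tag{2}
$$

The function $w\ge0$ is even, continuous and supported in $|x|\le R$, with $\int w=1$ and Fourier transform $\hat w>0$. An example is a multiple of $(R-|x|)_+^2$. We write $\|w\|=\sup w$.

The state is $e^{-\beta H}/Z$ on Fock space, with $\mu$ chosen to give mean particle number $N=nL^3$. Its one-body density matrix is $\gamma$. Put

$$
T_0=4\pi\big[n/\zeta(3/2)\big]^{2/3},\qquad t=(T/T_0)^{3/2},\qquad t_c=1-\kappa V_0 .
$$

We fix $w$, $V_0>0$ and $t>0$, so that $\beta\propto n^{-2/3}$. We first let $L\to\infty$, and then let

$$
n\to\infty,\qquad a/\log n\to\infty,\qquad a\le n^{1/5}. \tag{3}
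$$

The symbol $o(1)$ refers to this order of limits. Constants $c,C$ are independent of $n$, $a$ and $L$.

In terms of the recoil energy $E_r=\pi^2/a^2$ and the filling $f=na^3$, condition (3) holds when $V_0/E_r\to\infty$, $f\gg(V_0/E_r)^4$ and $\log f\ll\sqrt{V_0/E_r}$. The range of the interaction is a vanishing fraction of the lattice spacing.

A bar denotes a spatial average. For $t<1$, define $\nu>0$, $\sigma$ and a normalized orbital $\psi$ by

$$
\sigma=(\nu-V)_+,\qquad \bar\sigma=1-t,\qquad \psi=\sqrt{\frac{\sigma}{(1-t)L^3}}. \tag{4}
$$

Since $\overline{(V_0-V)_+}=\kappa V_0$, we have $t<t_c$ exactly when $\nu$ exceeds the saddle energy $V_0$ between neighboring wells.

Write $\mathcal N(\phi)=\sum_i\phi(x_i)$. An *averaging kernel* $\chi$ is a Schwartz probability density with compactly supported Fourier transform. It can be arbitrarily narrow. We put $\chi_x=\chi(x-\cdot)$.

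**Theorem.** *In the limit (3) the following hold.*

*(a) If $t<1$, then for every averaging kernel,*
$$
L^{-3}\int\big\langle[\mathcal N(\chi_x)/n-t-\sigma(x)]^2\big\rangle\,dx=o(1).
$$

*(b) If $t>t_c$, then for every large $n$ there is a $C_n$ such that $\gamma(x,y)\le C_ne^{-|x-y|/a}$ for all large $L$. In particular, there is no condensate.*

*(c) If $t<t_c$, then in operator norm*
$$
\big\|\gamma/N-(1-t)|\psi\rangle\langle\psi|\big\|=o(1).
$$

Parts (b) and (c) are the precise meaning of Eq. (1).

For comparison, remove the interaction and let $B$ be the width of the lowest band. Keeping only this band in the number equation at the transition gives $f\ge(e^{B/T_c^{\rm id}}-1)^{-1}$, so $T_c^{\rm id}\le(f+1)B$. The Mathieu bandwidth [9] is
$$
B\sim48\pi^{-1/2}E_r(V_0/E_r)^{3/4}e^{-2\sqrt{V_0/E_r}}.
$$
Under (3) it follows that

$$
T_c^{\rm id}/T_0\le\exp\big[-(2-o(1))\sqrt{V_0/E_r}\,\big]. \tag{5}
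$$

## III. Screening and the equation of state

For the moment let $\mu$ be arbitrary, and put $\sigma_\mu=(\mu-t-V)_+$. Let $P_0$ be the pressure of the uniform ideal gas at zero chemical potential.

**Lemma 1.** *Uniformly for bounded $\mu$,*
$$
\frac{\log Z}{\beta L^3}=P_0+n[P_1(\mu)+o(1)],\qquad
P_1=t(\mu-\bar V)-\frac{t^2}2+\frac12\overline{\sigma_\mu^2}. \tag{6}
$$

*Proof.* Fix $\epsilon>0$ and put $\rho_\epsilon=t+\sigma_\mu+\epsilon$ and $\hat\rho=\sum_i\delta_{x_i}$. Completing the square gives

$$
H=\sum_i[-\Delta_i+W(x_i)]-\frac n2\int\rho_\epsilon\,w*\rho_\epsilon+\mathcal D,\qquad
\mathcal D=\frac n2\int\Big(\frac{\hat\rho}n-\rho_\epsilon\Big)\,w*\Big(\frac{\hat\rho}n-\rho_\epsilon\Big)\ge0.
$$

Here $W=V-\mu+w*\rho_\epsilon-w(0)/2n$. Since $a\to\infty$, we have $W=(V-\mu+t)_++\epsilon+o(1)$ uniformly.

Let $p_s$ be the heat kernel of $\Delta$. The Golden-Thompson inequality gives $\mathrm{Tr}\,e^{-k\beta(-\Delta+W)}\le p_{k\beta}(0)\int e^{-k\beta W}$. Summing over $k$ with weight $1/k$ bounds the ideal-gas pressure in the potential $W$ by $P_0-nt\bar W+o(n)$. Hence

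$$
\frac{\log\mathrm{Tr}\,e^{-\beta(H-\mathcal D)}}{\beta L^3}\le P_0+n[P_1+O(\epsilon)+o(1)]. \tag{7}
$$

This proves the upper bound.

For the lower bound, take the ideal Gibbs state of $-\Delta+\epsilon$, with density matrix $\gamma_0$. Displace it by the coherent field $\sqrt n\,\varphi(x/a)$, where $\varphi$ is smooth, real and periodic. The entropy is unchanged and the kinetic energy density increases by $O(n/a^2)$. The exchange energy density is at most $C\int\gamma_0(x,0)dx\le C/\beta\epsilon=o(n)$. The remaining energy density is
$$
n\,\overline{(V-\mu)(t+\varphi^2)+\tfrac12(t+\varphi^2)^2}+o(n).
$$
Apply the Gibbs variational principle, let $\varphi^2$ approximate $\sigma_\mu$, and let $\epsilon\to0$. ∎

By convexity in $\mu$, the density divided by $n$ tends to $P_1'(\mu)=t+\bar\sigma_\mu$. The actual chemical potential therefore satisfies

$$
\mu=t+\nu+o(1)\quad(t<1),\qquad\quad \mu\le t+V_0-4\delta\quad(t>t_c) \tag{8}
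$$

for some fixed $\delta>0$.

Now let $t<1$. Equations (6) and (7) and the Peierls-Bogoliubov inequality give $\langle\mathcal D\rangle\le N[O(\epsilon)+o(1)]$. Since $|\hat\chi|^2\le C\hat w$, this proves part (a).

Repeat the argument with $W$ replaced by $W+1-\Theta$, where $\Theta$ is any one-body projection of rank two. The added constant lowers the right side of (7) by $nt$. By eigenvalue interlacing, $\Theta$ changes the logarithm of the trace by an amount bounded independently of $L$. The Peierls-Bogoliubov inequality then gives $\mathrm{Tr}(1-\Theta)\gamma\ge[t-o(1)]N$. The two largest eigenvalues of $\gamma$ thus obey

$$
N_1+N_2\le[1-t+o(1)]N. \tag{9}
$$

Nothing in this section distinguishes $t_c$. The transition concerns coherence between wells, which the leading-order pressure does not detect.

## IV. Path-integral scheme

### A. Loops and open paths

We use the Feynman-Kac representation [10]. A configuration consists of particle positions, called *vertices*, joined by Brownian *strands* of duration $\beta$. One strand enters and one leaves each vertex, so the strands form loops. A strand $\omega$ carries the factor $e^{\int(\mu-V(\omega))}$. Each pair of strands carries $e^{-U}$, where

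$$
U(\omega,\omega')=\frac1n\int_0^\beta w(\omega(s)-\omega'(s))\,ds.
$$

For sets of strands, $U(\cdot)$ and $U(\cdot,\cdot)$ denote the internal and mutual sums.

Let $W^s_{xy}$ be the Wiener measure of mass $p_s(x-y)$. Then $Z=\int_\eta e^{-U(\eta)}$, where

$$
\int_\eta=\sum_j\frac1{j!}\int\lambda^{\otimes j},\qquad
\lambda(d\omega)=\sum_{k\ge1}\frac1k\int dx\,W^{k\beta}_{xx}(d\omega)\,e^{\int(\mu-V)}.
$$

We write $\mathbb P,\mathbb E$ for the resulting law. Since $U\ge0$, every function $F\ge0$ of a loop satisfies

$$
\mathbb E\prod_{\omega\in\eta}[1+F(\omega)]\le\exp\int F\,d\lambda. \tag{10}
$$

The $m$-body density matrix $\gamma^{(m)}(\mathbf x,\mathbf y)$ is the weight, divided by $Z$, of configurations that also contain $m$ open paths joining $\mathbf x$ to $\mathbf y$ in any order. Each open path has at least one strand. Positivity of the operator gives

$$
\gamma^{(m)}(\mathbf x,\mathbf y)^2\le\gamma^{(m)}(\mathbf x,\mathbf x)\,\gamma^{(m)}(\mathbf y,\mathbf y). \tag{11}
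$$

Along with the vertex sum $\mathcal N(\phi)$ we use the time average

$$
X(\phi)=\frac1{n\beta}\sum_{\rm strands}\int_0^\beta\phi(\omega(s))\,ds.
$$

A set in place of $\phi$ means its indicator. The next bound is proved in Appendix A.

**Lemma 2.** *For $\mu$ bounded above, $\gamma(x,x)\le Cn$. Moreover, for $0\le\phi\le1$,*
$$
\mathbb E\,e^{\beta\mathcal N(\phi)}\le e^{Cn\beta\int\phi},\qquad
\mathbb E\,e^{n\beta X(\phi)}\le e^{Cn\beta\int\phi}. \tag{12}
$$

A *cell* will mean a cube of side $a$ centered on a minimum of $V$.

### B. Above the transition temperature

Let $t>t_c$. If $\mu\le-1$, dropping the interactions of the open path gives $\gamma(x,y)\le\sum_ke^{-k\beta}p_{k\beta}(x-y)$, and part (b) follows. We may therefore assume $-1\le\mu\le t+V_0-4\delta$.

On the faces of the cells $V\ge V_0$. Hence $V\ge V_0-\delta$ within a distance $c_1a$ of a face, for some fixed $c_1<1/4$. In this subsection take $M=\lceil2\log n/(\delta\beta)\rceil$ and $\tau=M\beta$.

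**Decomposition of the open path.** The first *stay* runs from the initial vertex to the last vertex in the same cell, and may be empty. The next $M$ strands form a *crossing*. Repeat from the end of the crossing. The stays belong to distinct cells $C_0,\dots,C_m$, and each crossing touches a face. Only the last crossing can have fewer than $M$ strands.

Call a complete crossing *slow* if its diameter is at most $c_1a$. Its one-body factor is at most $e^{(t-3\delta)\tau}$, which may be large. We must show that the repulsion of the thermal cloud compensates for it.

**The thermal cloud.** Let $\Omega$ consist of the $m_s$ slow crossings and $\Xi$ of the stays. Let $\phi$ equal $C\tau/n$ on the cells $C_j$ and all cells touching them, and zero elsewhere. We claim that

$$
\int_\eta e^{-U(\eta\cup\Xi)-U(\Omega,\eta)}\le e^{-(t-\delta)\tau m_s}\int_\eta e^{-U(\eta\cup\Xi)+n\beta X(\phi)}, \tag{13}
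$$

where $X$ counts the strands of $\eta\cup\Xi$.

Set $F(\omega)=U(\Omega,\omega)$ for loops with at most $k_0$ strands and diameter at most one, and $F=0$ otherwise. At most 27 slow crossings come near such a loop, so $F\le C\tau/n$. Put $\lambda'=(1-e^{-F})\lambda$. Translation invariance of Wiener measure and $\int w=1$ give its total mass:

$$
|\lambda'|=\tau m_s\Big[\frac t{\zeta(3/2)}\sum_{k\le k_0}k^{-3/2}+o(1)\Big].
$$

Fix $k_0$ so that $|\lambda'|\ge(t-\delta/2)\tau m_s$.

Insert $1=\prod_{\omega\in\eta}[e^{-F}+(1-e^{-F})]$ in the integral on the right of (13) and expand. The integral is then at least

$$
e^{|\lambda'|}\int_\eta e^{-U(\eta\cup\Xi)-\sum_\eta F+n\beta X(\phi)}\;\mathbb E'e^{-U(\eta',\eta\cup\Xi)-U(\eta')},
$$

where $\eta'$ is a Poisson process of intensity $\lambda'$. The mean potential produced by $\eta'$ is at most $\phi$, and $\mathbb E'U(\eta')=o(1)|\lambda'|$. Jensen's inequality and $\sum_\eta F\le U(\Omega,\eta)$ prove (13).

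**Summation.** Drop all other interactions of the crossings. Including the gain in (13), a complete crossing between cells at maximum-norm distance $d\ge1$ has a kernel bounded by $Cn^{-4}e^{-d^2}$. For a slow crossing this follows from $d=1$ and $e^{-2\delta\tau}\le n^{-4}$. For the others it follows from the Gaussian bound $Ce^{\mu\tau-ca^2d^2/\tau}$ and $a\gg\log n$. An incomplete last crossing contributes at most $C_ne^{-3d}$.

Now integrate the endpoints of the stays over their cells. An empty stay gives $a^3$. By (11) in the potential $V-\phi$, the nonempty stays and the loops give at most

$$
\mathbb E\Big[e^{n\beta X(\phi)}\prod_{j\ \rm nonempty}a^3\mathcal N(C_j)\Big]\le(Cna^6)^{m+1}.
$$

To obtain the last inequality, use the Schwarz inequality, then $\mathcal N^2\le2(na^3)^2e^{\mathcal N/na^3}$ and (12). The cells are distinct, and $n\beta\int\phi\le C\beta\tau a^3(m+1)$ with $\beta\tau a^3\to0$.

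Since $na^6\le n^3$, a complete crossing and its stay together cost at most $Cn^{-1}e^{-d^2}$. For large $n$ the sum over sequences of cells converges, even with an extra weight $e^{2d}$ per step. Thus, for any two cells $A,A'$,
$$
\int_A\int_{A'}\gamma\le C_ne^{-2d(A,A')}.
$$
Removing the first and last strands gives the pointwise inequality $\gamma\le C(p_\beta+p_{2\beta}+p_\beta\gamma p_\beta)$. This proves part (b). ∎

### C. Below the transition temperature

Let $t<t_c$. We bound $\gamma$ from below by an overlap of two probability laws, and compare those laws by shifting path midpoints along random routes. This strategy is that of Ref. [8], and builds on Refs. [11,12]. To reach $T$ of order $T_0$, we apply it to pieces of loops that wind many times around imaginary time. Auxiliary bonds, in the manner of Ref. [13], make these pieces exactly independent.

Fix $\delta>0$ with $V_0<\nu-2\delta$. Tile the cells by cubic *blocks* of side $\ell\in[\ell_0,2\ell_0]$, with $a/\ell$ odd. Here $\ell_0>2+2R$ is fixed so that
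$$
3\pi^2/(\ell_0-2-2R)^2\le\delta/4.
$$
A block is *wet* if $V\le\nu-2\delta$ at its center. By (8), $\mu-V\ge t+\delta$ throughout a wet block.

Moving a coordinate toward the well center lowers $V$, so each wet block is joined to that center by $O(a)$ wet blocks. The blocks along the lattice axes are all wet and join neighboring centers. This is where $t<t_c$ is used.

Choose a small fixed $\tau$, adjusted by $o(1)$ so that $M=\tau/\beta$ is an integer. Put $K=n^{1/4}$ and $q=K/n$. Then

$$
Mq\to0,\qquad K/n\beta\to0,\qquad a/K\to0. \tag{14}
$$

We write $\epsilon_\tau$ for errors that vanish when $n\to\infty$ and then $\tau\to0$, at fixed $\delta$.

#### 1. Free segments

Call a loop *long* if it has more than $2M$ strands, and *short* otherwise. Mark each vertex independently with probability $q$. A marked vertex on a long loop is a *center* if there is no other mark within $2M$ steps.

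The $M$ strands before a center and the $M$ strands after it are the two *halves* of a *segment*. The outer endpoints of the halves are its *entry* and *exit*. At least one strand separates consecutive segments.

A segment is *confined* if each half stays within $5\ell$ of its outer endpoint. The interaction of two halves, or of a half with itself, is at most $u_n=\|w\|\tau^2/n\beta$.

Consider all pairs of halves of confined segments whose outer endpoints are within $10\ell+R$. Independently place a bond on each pair with probability $1-e^{U-u_n}$, where $U$ is the interaction of the pair. An unbonded pair then has total weight $e^{-u_n}$, whatever its paths. A confined segment without bonds is *free*. The *environment* consists of all strands outside confined segments.

Condition on everything except the interiors of the $J$ free segments and the pairing of their entries $x_i$ with their exits $y_j$. Any refilling by confined segments, marked only at their centers and with any pairing, reproduces the same conditioning data. Its weight is a constant times a product over halves.

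Define
$$
\alpha_i(z)=\int W^\tau_{x_iz}(d\omega)\,\mathbf 1_{\rm confined}\,e^{\int(\mu-V)-U(\omega)-U(\omega,{\rm env})},
$$
and define $\alpha_j'(z)$ similarly for a half from $z$ to $y_j$. Let $\Phi=\mathrm{per}[\alpha_i(z_k)]$ and $\Phi'=\mathrm{per}[\alpha'_j(z_k)]$ be the permanents. The refillings have total weight $\mathcal Z=\int\Phi\Phi'\,d^Jz/J!$.

Now also condition on the pairing $\pi$, and call the full conditioning $\mathcal F$. The centers $z_i$ of the free segments become independent, with probability densities $h_i\propto\alpha_i\alpha'_{\pi(i)}$.

#### 2. An overlap bound

In a configuration contributing to $\gamma(x,y)$, regard the two ends of the open path as one vertex, marked with probability one. Mark the other vertices and place bonds as before. Keep only the configurations in which this split vertex is the center of a free segment. They have the same conditioning data as above, with one factor $q$ fewer. Therefore

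$$
\gamma(x,y)\ge\frac1q\,\mathbb E\,\frac1{\mathcal Z}\int\Phi(y,\mathbf z)\Phi'(x,\mathbf z)\frac{d^{J-1}z}{(J-1)!},
$$

where $J=0$ contributes zero.

Symmetrize in $x,y$ and use the arithmetic-geometric mean inequality. The function $\Phi\Phi'/\mathcal Z$ is the conditional average over $\pi$ of $\mathcal H=\mathrm{per}[h_i(z_k)]$. Concavity of the geometric mean then gives

$$
\gamma(x,y)\ge\frac nK\,\mathbb E\int\sqrt{\mathcal H(x,\mathbf z)\mathcal H(y,\mathbf z)}\,\frac{d^{J-1}z}{(J-1)!}. \tag{15}
$$

Expanding the permanent shows that

$$
\mathcal H(x,\mathbf z)\frac{d^{J-1}z}{(J-1)!}=\sum_ih_i(x)P^{(i)}(d\mathbf z), \tag{16}
$$

where $P^{(i)}$ is the conditional law of the *unlabeled* centers other than $z_i$. We shall show that this law hardly depends on which label is removed.

#### 3. Moving the missing center

Let $I_Q$ be the set of free segments with entry and exit in the block $Q$, and let $Q^+$ be the $(10\ell+R)$-neighborhood of $Q$. Consider the $\mathcal F$-measurable conditions

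$$
{\rm(G1)}\quad|I_Q|\ge c_0K,\qquad\qquad{\rm(G2)}\quad X_{\rm env}(Q^+)\le C_0.
$$

A family of events $E_Q$ is *sparse* if $\mathbb P(\bigcap_{Q\in S}E_Q)\le e^{-cK|S|}$ for every set $S$ of blocks. Appendix B proves the following.

**Lemma 3.** *There are $c_0,C_0>0$, independent of $\tau$, such that for small $\tau$ and large $n$ the failures of (G2), and the failures of (G1) in wet blocks, are sparse.*

Call a cell *good* if all its wet blocks satisfy both conditions. Any $m$ given cells are all bad with probability at most $(a^3e^{-cK})^m$.

Under (G2), a confined half with outer endpoint within distance one of $Q$ interacts with the environment by at most $\|w\|C_0\tau$. This has two consequences.

First, every $l\in I_Q$ has $h_l\ge c(\tau)>0$ on the 27 blocks around $Q$.

Second, call a free label $i$ *tame* if its entry and exit are within distance one and (G2) holds at its entry block. Let $G_i$ be the Gaussian midpoint density of the free bridge between them, and $c_i$ its mean. For $|z-c_i|\le1$, the halves are confined with free probability $1-\epsilon_\tau$ and have weights $1+O(\epsilon_\tau)$. Hence

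$$
h_i\ge\tilde h_i:=(1-\epsilon_\tau)\,G_i\,\mathbf 1_{|z-c_i|\le1},\qquad\int\tilde h_i\ge1-\epsilon_\tau. \tag{17}
$$

The $\tilde h_i$ are translates of one function. Put $\varrho=\sum_{\rm tame}\tilde h_i$.

We need one geometric fact, proved in Appendix C.

**Lemma 4.** *Suppose any $m$ given cells are all bad with probability at most $p^m$, and let $p,\epsilon\to0$. For any cells $A,A'$ there is an event $E$ of probability $1-o(1)$, determined by the bad cells, on which one can draw a random nearest-neighbor route $\Gamma$ of good cells from $A$ to $A'$. Two conditionally independent routes satisfy*
$$
\mathbb E\big[\mathbf 1_E\,(e^{\epsilon|\Gamma\cap\Gamma'|}-1)\big]=o(1).
$$
*Both estimates are uniform in $A,A'$.*

Let $i\ne j$ be tame labels whose entries lie in wet blocks of $A$ and $A'$. Refine $\Gamma$ to a self-avoiding path $Q_1,\dots,Q_k$ of wet blocks between these entry blocks, using $O(a)$ blocks per cell. Choose labels $l_m$ independently and uniformly from $I_{Q_m}\setminus\{i,j\}$.

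Let $e_0$ and $e_k$ be the normalized versions of $\tilde h_i$ and $\tilde h_j$. For $0<m<k$, let $e_m$ be the uniform density on $Q_m$. Let $P$ be the product law of all centers except $i,j$. Define $P^+$ by replacing each $h_{l_m}$ with $e_m$, and $P^-$ by replacing it with $e_{m-1}$. In both cases average over the route and labels.

Adding an independent point of density $e_0$ to $P^+$ gives the same unlabeled law as adding a point of density $e_k$ to $P^-$. Indeed, both contain one point of each density $e_0,\dots,e_k$.

In the second moment of $dP^\pm/dP$, a label used by only one of the two routes integrates to one. A shared label contributes at most $C(\tau)$. The sets $I_Q$ are disjoint, so a label can be shared only in a common block, and then with probability $O(1/K)$. Thus

$$
\int\Big(\frac{dP^\pm}{dP}\Big)^2dP\le\mathbb E_{\Gamma,\Gamma'}\exp\Big(\frac{C(\tau)a}K|\Gamma\cap\Gamma'|\Big).
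$$

The laws $P^{(j)}$ and $P^{(i)}$ are obtained from $P$ by adding points of densities $h_i$ and $h_j$. By (14), (17) and Lemma 4, their total variation distance is at most $\epsilon_\tau+\Delta_{AA'}$. Here $\Delta_{AA'}\in[0,1]$ does not depend on $i,j$, equals one off $E$, and has $\mathbb E\Delta_{AA'}=o(1)$.

The square-root overlap of two probability laws is at least one minus their total variation distance. Insert (16) in (15), keep the tame labels and use concavity again. For $V(x),V(y)\le\nu-3\delta$, the contributing labels enter in wet blocks of boundedly many cells. We obtain

$$
\gamma(x,y)\ge\frac nK\,\mathbb E\Big[\sqrt{\varrho(x)\varrho(y)}\,\big(1-\epsilon_\tau-\Delta(x,y)\big)_+\Big],\qquad\mathbb E\Delta(x,y)=o(1), \tag{18}
$$

uniformly in the separation of $x$ and $y$.

#### 4. Counting the centers

It remains to show that

$$
L^{-3}\int\mathbb E\,(\sigma-\varrho/K)_+\,dx\le\epsilon_\tau. \tag{19}
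$$

Choose an averaging kernel $\chi$ so narrow that convolution changes each $\tilde h_i$ by at most $\tau$ in $L^1$. The expected number of marks is $KL^3$. By (17), we may therefore replace $\varrho$ in (19) by $\chi*\sum_{\rm tame}h_i$. This is the conditional expectation of $\sum_{\rm tame}\chi_x(z_i)$, so by Jensen's inequality it suffices to treat that sum.

We can extend the sum to all marked vertices on long loops. The expected numbers of added vertices per unit volume are:

- At most $4MqK=o(K)$ that have another mark nearby.
- At most $\epsilon_\tau K$ whose segment has diameter greater than one.
- $O(K^2u_n)=o(K)$ whose segment has a bond.
- $o(K)$ whose entry block violates (G2).

The last three bounds use the moment estimates stated after (B1), together with Lemma 3.

Averaging over the marks replaces the extended sum, divided by $K$, with $\mathcal N_{\rm long}(\chi_x)/n$. The mean square error is $O(1/K)$. For short loops, (10) and $Mq\to0$ give
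$$
\mathbb E\,e^{q\mathcal N_{\rm short}(\chi_x)}\le e^{K(t+o(1))}.
$$
Hence $\mathbb E[\mathcal N_{\rm short}(\chi_x)/n-t]_+=o(1)$. Part (a) now yields (19).

In (18), replace $\varrho/K$ by $\min(\sigma,\varrho/K)$ and integrate against $\psi(x)\psi(y)$. The kernel $\gamma$ is nonnegative, and $\sigma\le3\delta$ on the omitted region. Letting $n\to\infty$, $\tau\to0$ and $\delta\to0$, in that order, gives

$$
\langle\psi,\gamma\psi\rangle\ge[1-t-o(1)]N.
$$

With (9), this forces $N_1/N\to1-t$ and $N_2/N\to0$. The overlap of $\psi$ with the leading eigenvector then tends to one. This proves part (c). ∎

## V. Results

We now restore the energy scale $gn$.

### A. Transition temperature

Each $\sin^2\pi y_i$ in (1) has probability density $1/(\pi\sqrt{u(1-u)})$. Expanding $(1-u)^{-1/2}$ and integrating over the simplex gives

$$
\kappa=\frac8{15\pi^2}\Big(1+\frac3{14}+\frac{11}{168}+\cdots\Big)\simeq0.072.
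$$

A mean interaction energy just above 7.2% of the lattice depth thus restores a transition temperature of order $T_0$. In terms of the Born scattering length, $gn=(8/\pi)(a_s/a)fE_r$, so the threshold is $a_s/a\simeq0.028\,V_0/fE_r$.

Beyond the threshold, the limiting ratio $T_c/T_0$ increases strictly with $g$. Equations (1) and (5) give

$$
T_c/T_c^{\rm id}\ge\exp\big[(2-o(1))\sqrt{V_0/E_r}\,\big].
$$

### B. Condensate fraction

The limiting condensate fraction is $1-(T/T_0)^{3/2}$ below $T_c$ and zero above it. It therefore jumps by $\kappa V_0/gn$ at $T_c$. This jump is a property of the limit (3) and does not imply a first-order transition at finite depth.

Between $T_c$ and $T_0$, part (a) shows that the atoms in excess of the thermal cloud already form droplets in the wells. They become one condensate when the droplets meet at the saddle points.

### C. Local boson density

For $T<T_0$ the limiting density is $nt+(\nu-V)_+/g$. When $(1-t)gn\ge3V_0/2$, this equals

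$$
n\Big[1-\frac{V-\bar V}{gn}\Big].
$$

The single-harmonic form assumed in Ref. [1] is then asymptotically exact, with modulation amplitude $V_0/gn$. For weaker repulsion the excess density vanishes on part of each cell, and that form fails. In particular, it fails at the transition, where $(1-t)gn=\kappa V_0$.

### D. Boson momentum distribution

By part (c), the occupation of a plane wave at a reciprocal lattice vector $G$ satisfies, below $T_c$,

$$
N_G/N=\Big|\overline{\sqrt\sigma\,e^{-iG\cdot x}}\Big|^2+o(1).
$$

For $V_0\ll(1-t)gn$, the ratio of a first side peak to the central peak is $[V_0/8(1-t)gn]^2$ to leading order. This quantifies the suppression of side peaks noted in Ref. [1]. Above $T_c$, no momentum state is macroscopically occupied.

## VI. Conclusion

We have determined the limiting transition temperature and condensate of a repulsive continuum Bose gas in a deep optical lattice, without a Hartree-Fock, single-band or density ansatz. The transition occurs when the chemical potential, less the repulsion of the thermal cloud, reaches the saddle energy. This proves for a periodic potential the percolation criterion used for disorder in Ref. [4].

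The theorem is asymptotic and gives no convergence rate at experimental parameters. It concerns a soft potential whose range is small compared with the lattice spacing but large compared with the interparticle distance. Hard cores, unit filling and the critical region around $t_c$ are not covered.

## Appendix A: Density bound

We prove Lemma 2. Multiply the weight of every strand by either $e^{\int\phi(\omega)}$ or $e^{\beta[\phi(\omega(0))+\phi(\omega(\beta))]/2}$, with $0\le\phi\le1$. Both modifications correspond to positive density operators, so (11) still holds. The one-body factor of a strand is at most $e^{\beta\mu_1}$, for a fixed $\mu_1>0$.

Let $m_*=\sup_x\gamma(x,x)$ in the modified model. It is finite, since removing both end strands bounds $\gamma$ by $C_n(1+\iint\gamma)$.

Choose $r,w_*>0$ with $w\ge w_*$ on $|x|\le3r$. Choose $\theta=M_0\beta$, converging to a small positive constant, so that $e^{\theta\mu_1}$ times the probability of a Brownian displacement exceeding $r$ within time $\theta$ is at most $1/4$. Let $B_r$ be the ball of radius $r$ around $x$.

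Open paths with at most $M_0$ strands contribute at most $Cn$ to $\gamma(x,x)$. From any longer path, remove the first $M_0$ strands. If the removed piece leaves $B_r$, its contribution is at most $m_*/4$. Otherwise its interaction with the remainder is at least $\theta w_*X(B_{2r})$, which is an external potential. Apply (11) with this potential, and then the Schwarz inequality in the endpoint of the piece:

$$
\gamma(x,x)\le Cn+\frac{m_*}4+C\Big(m_*\,\mathbb E\big[\mathcal N(B_r)e^{-\theta w_*X(B_{2r})}\big]\Big)^{1/2}.
$$

The count $\mathcal N(B_r)$ is at most $nX(B_{2r})$ plus the number of strands that start in $B_r$ and leave $B_{2r}$. Removing one such strand bounds their expected number by $o(1)(1+m_*)$, since a displacement $r$ in time $\beta$ has weight exponentially small in $1/\beta$.

The function $Xe^{-\theta w_*X}$ is bounded, so the expectation is at most $Cn+o(1)m_*$. Taking the supremum over $x$ gives $m_*\le Cn$.

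Finally, replace $\phi$ by $s\phi$ and differentiate the logarithms of the expectations in (12). Each derivative is $\beta\int\phi(x)\gamma(x,x)dx$ in the corresponding modified model. Integration over $0\le s\le1$ proves (12). ∎

## Appendix B: Supply of free segments

We prove Lemma 3. For large $n$, a finite union of sparse families is sparse. It also suffices to check sparseness for blocks separated by any fixed distance.

**Upper bounds.** The failures of (G2) are sparse for large $C_0$, by (12) and $n\beta\gg K$.

Let $F\ge0$ be a bounded function of a path of duration $2\tau$, invariant under time reversal. Let $k(x)$ be its free Brownian expectation from $x$. Then

$$
\mathbb E\prod_{\rm segments}(1+F)\le\exp\Big(CK\int k\Big), \tag{B1}
$$

with $C$ independent of $\tau\le1$.

To see this, expand the product and remove the $m$ selected segments. Their marks cost $q^m$, and the remainder contributes to $\gamma^{(m)}$. By (11), this kernel is at most the mean of its two diagonal values. Time reversal makes the two terms equal. The sum is therefore at most $\mathbb E\prod_{\rm vertices}[1+qe^{2\tau\mu}k(x)]$. Since $q/\beta\to0$, (12) gives (B1).

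Call a segment *fast* if its diameter exceeds one. Taking $F=(e-1)\mathbf 1_{\rm fast}$ shows that the expected number of fast segments per unit volume is at most $\epsilon_\tau K$. Next take $1+F$ to be the exponential of the number of outer endpoints in a given set. This shows that the number of outer endpoints in $Q^+$ has second moment $O(K^2)$, and that the events where it exceeds $CK$ are sparse.

**Long loops in wet blocks.** Let $Q'\supset Q''$ be the cubes concentric with $Q$ of sides $\ell-2$ and $\ell-2-2R$. Put $b=\delta/(8\|w\|)$. We show that the events $X_{\rm long}(Q')<b$ are sparse in wet blocks.

Consider loops inside $Q''$ with exactly $k=\lceil bn\rceil$ strands, and write $s_*=k\beta$. These loops are long. By the lowest Dirichlet eigenvalue of $Q''$, their free loop measure is at least $k^{-1}e^{-\delta s_*/4}$. Their self-interaction is at most $b\|w\|s_*$.

Let $\phi_Q$ be the convolution of $w$ with the one-time probability density of such a free loop. It is supported in $Q'$, is bounded by $\|w\|$, and has integral one. The mean interaction of the loop with a given configuration is $s_*X(\phi_Q)$.

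For fixed $\theta>0$, (10) gives
$$
\mathbb E\exp\Big[\theta n\beta\sum_{Q\in S}X_{\rm short}(\phi_Q)\Big]\le\exp\Big[\theta e^{2\theta\tau\|w\|}n\beta(t+o(1))|S|\Big].
$$
With $\theta$ small, the events $X_{\rm short}(\phi_Q)>t+\delta/4$ are therefore sparse.

Suppose instead that $X_{\rm short}(\phi_Q)\le t+\delta/4$ and $X_{\rm long}(Q')<b$. By Jensen's inequality, inserting one of our loops multiplies the weight by at least

$$
k^{-1}\exp\Big\{s_*\Big[(t+\delta)-\frac\delta4-\Big(t+\frac\delta4\Big)-2b\|w\|\Big]\Big\}=k^{-1}e^{\delta s_*/4}.
$$

The original configuration contains no such loop, so the insertion is injective. Loops inserted in different blocks do not interact. The probability of this case in all $Q\in S$ is thus at most $(ke^{-\delta s_*/4})^{|S|}$. Since $s_*\gg K$, the claim follows.

**From loops to segments.** For a vertex $v$ on a long loop, let $\varphi_Q(v)\in[0,1]$ be the fraction of time its two adjacent strands spend in $Q'$. Then $\sum_v\varphi_Q(v)=nX_{\rm long}(Q')$, and $\varphi_S=\sum_{Q\in S}\varphi_Q\le1$.

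Divide each long loop into arcs of between $2M+1$ and $4M+1$ vertices. Use five colors so that arcs at distance at most two have different colors. Arcs of one color contribute independently to $\sum_{\rm centers}\varphi_S$, and each contributes at most two. Keep the color with the largest total $\varphi_S$. A vertex is a center with probability $q(1-o(1))$, and $e^{-y}\le1-0.4y$ on $[0,2]$. Hence

$$
\mathbb E_{\rm marks}\exp\Big(-\sum_{\rm centers}\varphi_S\Big)\le\exp\Big(-\frac K{15}\sum_{Q\in S}X_{\rm long}(Q')\Big).
$$

Outside a sparse family, wet blocks therefore have $\sum_{\rm centers}\varphi_Q\ge bK/30$.

Apply (B1) with $F=(e^{\varphi_S}-1)\mathbf 1_{\rm fast}$. Translation invariance gives $\int k\le\epsilon_\tau|S|$. For small $\tau$, fast segments thus contribute at most $bK/60$, outside another sparse family. At least $bK/60$ segments of diameter at most one then touch $Q'$. They are confined and lie in $Q$.

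Finally, suppose there are at most $CK$ outer endpoints in $Q^+$. The number of bonds on halves with outer endpoint in $Q$ is then a sum of independent Bernoulli variables with total mean $O(K^2u_n)=o(K)$. These sums are conditionally independent for separated blocks. By Chernoff's bound, the events where they exceed $bK/240$ are sparse. Each bond affects at most two segments, so (G1) holds with $c_0=b/120$. ∎

## Appendix C: Random routes

We prove Lemma 4 by a multiscale construction in the spirit of Ref. [11], with detours as in Ref. [8]. Distances here are in units of $a$. The case $A=A'$ is immediate.

**Routes without obstacles.** Choose $J$ with $2^J\le|A-A'|<2^{J+1}$. Consider the curve
$$
A+2^{-J}s(A'-A)+z(s),\qquad0\le s\le2^J,\qquad z=\sum_{0\le j<J}z_j.
$$
Each $z_j$ vanishes at both ends and is linear between multiples of $2^j$. Its interior node values are independent and uniform in a transverse disk of radius $2^{3j/4}$. The curve is uniformly Lipschitz. The cells it meets contain a nearest-neighbor route $\Gamma_0$.

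For two independent copies, the Lipschitz bound gives
$$
Y:=\sum_{u\in\Gamma_0,\,v\in\Gamma_0'}e^{-|u-v|}\le C\sum_{i=0}^{2^J}Y_i,\qquad Y_i=e^{-c|z(i)-z'(i)|}.
$$

Let $\mathcal G_i$ be generated by $z'$ and, for every $j$, the nodes of $z_j$ at positions below $i+2^j$. It determines $Y_0,\dots,Y_i$.

For $i'>i$, put $d=\min(i'-i,2^J-i')$. If $d\ge2$, choose $j$ with $2^{j+1}\le d<2^{j+2}$. The level-$j$ node nearest to $i'$ is interior, is independent of $\mathcal G_i$, and enters $z(i')$ with weight at least $1/2$. The conditional planar density of $z(i')$ is thus at most $Cd^{-3/2}$.

It follows that $\mathbb E[\sum_{i'\ge i}Y_{i'}\mid\mathcal G_i]\le C$. Expanding the exponential in ordered sums gives, for small $\epsilon$,

$$
\mathbb E\,e^{\epsilon Y}\le(1-C\epsilon)^{-1}. \tag{C1}
$$

**Detours.** Define clusters of bad cells using adjacency through faces, edges or corners. There are at most $C^m$ connected sets of size $m$ containing a given cell. With probability $1-o(1)$, no cluster contains or encloses $A$ or $A'$, and none has diameter above $\sqrt{L/a}$. Let $E$ be this event. For large $L$, all possible routes $\Gamma_0$ and the clusters they meet then fit in a box that does not wrap around the torus, so we may work in $\mathbb Z^3$.

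We use Kesten's boundary theorem [14]. For a finite cluster, consider the outside cells that touch it and can be joined to infinity by a nearest-neighbor path avoiding it. These cells form a nearest-neighbor connected set. Here they are all good. Successively replace the part of $\Gamma_0$ between its first and last visits to a cluster by a path in this boundary. This gives $\Gamma$.

Thicken the bad set by one cell in every direction. It satisfies the same type of probability bound, with $p'=(27p)^{1/125}$. Every common cell of $\Gamma,\Gamma'$ lies either in $\Gamma_0\cap\Gamma_0'$ or in a component of the thickened set that meets both original routes.

Let $S_*$ be the total size of these components. Sum over families of disjoint connected sets $D$ that meet both routes:

$$
\mathbb E[e^{S_*}\mid\Gamma_0,\Gamma_0']\le\exp\sum_D(ep')^{|D|}\le e^{o(1)Y}.
$$

The last step holds because a connected set containing $u$ and $v$ has at least $c|u-v|$ cells. Since $|\Gamma\cap\Gamma'|\le Y+S_*$, (C1) proves the lemma. ∎
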